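\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\zz}{\mathfrak z}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\Av}{Av}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On the greatest prime factor of $ab+1$ for sparse sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute $\delta>0$ such that, for large $N$ and arbitrary sets of integers $\A,\B\subset[1,N]$ with $|\A||\B|\ge N^{2-\delta}$, a positive proportion of the numbers $ab+1$ have a prime factor greater than $N^{1.31}$.
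\end{abstract}

\maketitle

\section{Introduction}

Let $P^+(n)$ denote the greatest prime factor of an integer $n\ge2$. To an integer $N$ and two non-empty sets of integers $\A,\B\subset[1,N]$ we attach the number
$$
\varGamma^+(\A,\B,N):=\max_{a\in\A,\ b\in\B}P^+(ab+1).
$$
We look for lower bounds which depend only on $N$, $|\A|$ and $|\B|$. The question goes back to S\'ark\"ozy and Stewart \cite{SaSt}, who conjectured that $\varGamma^+(\A,\B,N)\gg_\eps N^2$ when both sets have more than $\eps N$ elements. Our starting point is the following result of Fouvry.

\begin{theorema}[{\cite[Theorem 3]{Fo}}]\label{A}
Fix $0<\kappa<1$. Uniformly for $|\A|\ge|\B|\ge N/(\log N)^{\kappa}$, we have, as $N\to\infty$,
$$
\varGamma^+(\A,\B,N)\ge N^{1+(1-o(1))|\A|/N}.
$$
\end{theorema}

Before this, Stewart \cite{St} had obtained the exponent $1+(1-\eps)(|\B|/N)^2$, limited to $4/3$, when $|\A|\ge|\B|\gg N(\log\log N/\log N)^{1/2}$. Matom\"aki \cite{Ma} allows $|\B|$ to be as small as $|\A|N^{-c|\A|/N}$. She requires $|\A|\gg N/\log N$, and her exponent is $1+O(|\A|/N)$.

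These theorems share two limitations. One of the sets must have $\gg N/\log N$ elements, and the exponent tends to $1$ with the densities. In the proof of Theorem \ref{A}, for instance, the primes $p>N$ are counted after replacing $\A$ by the whole interval $[1,N]$, and this costs a factor $N/|\A|$.

\subsection{The case of sparse sets}
We remove both limitations.

\begin{theorem}\label{main}
There exist absolute constants $\delta>0$ and $N_0$ with the following property. If $N\ge N_0$ and if $\A,\B\subset[1,N]$ satisfy
$$
|\A||\B|\ge N^{2-\delta},
$$
then at least $|\A||\B|/500$ pairs $(a,b)\in\A\times\B$ satisfy $P^+(ab+1)>N^{1.31}$. In particular,
$$
\varGamma^+(\A,\B,N)>N^{1.31}.
$$
\end{theorem}

For two sets of density $(\log N)^{-1/2}$, Theorem \ref{A} gives the lower bound $N\exp((1-o(1))\sqrt{\log N})$, which we replace by $N^{1.31}$. Theorem \ref{main} improves on Theorem \ref{A} whenever $|\A|\le0.31N$; for denser sets Theorem \ref{A} is the stronger of the two. Our main interest, however, is in two sets whose densities are negative powers of $N$. For such sets we know of no earlier bound exceeding $N$.

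Initial intervals show that no general lower bound can exceed $|\A||\B|+1$. We expect $(|\A||\B|)^{1-o(1)}$ to be a lower bound in the range of Theorem \ref{main}, and we do not prove this. We have not computed $\delta$, and a finer sieve would slightly increase the exponent $1.31$.

\subsection{The method}
We use the Chebyshev--Hooley method \cite{Ho}, as do the papers quoted above, but we keep both sets throughout. This requires the distribution of $ab+1$ to moduli greater than $N$, with arbitrary coefficients on $a$ and $b$ and with a saving of a power of $N$. Theorem \ref{dist} below provides it for factorable moduli up to $N^{5/4-\eps}$.

We then combine the linear sieve with Harman's sieve \cite{Ha}. Here we follow the plan of Merikoski's work \cite{Me} on $n^2+1$, in which the same Type II range occurs. Sparse sets can be very badly distributed to small moduli. We therefore use only moduli without small prime factors, and we control the small primes by an inequality of S\'ark\"ozy and Stewart. The Siegel--Walfisz theorem is not used.

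\section{Tools from analytic number theory}

The letter $p$ denotes a prime, $\gamma$ is Euler's constant, and $r\sim R$ means $R<r\le2R$. We write
$$
\ell(n):=\frac{\log n}{\log N},
$$
and $\zz_u$ is the characteristic function of the integers having no prime factor $\le N^u$. The symbol $o(1)$ refers to $N\to\infty$, the parameters $\eta,\eps,\sigma,\dots$ being fixed.

\subsection{Convolutions in arithmetic progressions}
Let $(\alpha_a)$ and $(\beta_b)$ be real sequences, bounded by $1$ in absolute value and supported in $[1,N]$. Put
$$
S(d):=\sum_{ab\equiv-1\bmod d}\alpha_a\beta_b .
$$
Moduli below $N$ are covered by the large sieve.

\begin{proposition}\label{LS}
For $0<\eta<1/2$ we have
$$
\sum_{r\le N^{1-\eta}}\zz_\eta(r)\Bigl|S(r)-\frac{S(1)}r\Bigr|\ll_\eta N^{2-\eta}(\log N)^2 .
$$
\end{proposition}

\begin{proof}
Expand $S(r)$ in characters modulo $r$. Since $r$ has $O_\eta(1)$ prime factors, all greater than $N^\eta$, the principal character gives $S(1)/r+O_\eta(N^{2-\eta}/r)$. Any other character has a conductor $f>N^\eta$. Write $r=ef$, so that $\varphi(r)\ge\varphi(e)\varphi(f)$. For fixed $e$, apply the large sieve \cite[Theorem 7.13]{IK} to the two sequences restricted to integers coprime to $e$. The conductors $f\sim F$ contribute $\ll N(F+N/F)/\varphi(e)\ll N^{2-\eta}/\varphi(e)$. It remains to sum over $e$ and over dyadic $F$.
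\end{proof}

In \S\ref{proofdist} we shall prove the following estimate, which goes beyond $N$.

\begin{theorem}\label{dist}
Let $0<\eta<1/2$, and let $R,Q\ge1$ satisfy
$$
N^\eta\le R\le N^{1-\eta},\qquad RQ^4\le N^{2-\eta}.
$$
For all real coefficients with $|c_q|\le\zz_\eta(q)$, we have
$$
\sum_{r\sim R}\ \Bigl|\sum_{q\le Q}c_q\Bigl(S(qr)-\frac{S(r)}q\Bigr)\Bigr|\ll_\eta N^{2-\eta/65}.
$$
\end{theorem}

In terms of $x=N^2$, the moduli $qr$ reach $x^{5/8-\eps}$. Estimates for balanced convolutions to factorable moduli slightly beyond $x^{1/2}$ occur in the work of Zhang \cite{Zh}; see also \cite[Proposition 8.2]{May}. As in those works, we keep the factor $r$ outside the Cauchy--Schwarz inequality. The exponent $5/8$ is the one obtained by Pascadi \cite{Pa} for primes with triply-well-factorable weights, from estimates for unbalanced convolutions.

Our proof leads to a lattice point problem in $SL_2(\Z)$. To solve it we borrow two ideas from Grimmelt and Merikoski \cite{GM}: the kernel is split into three factors, and the sum over the level is absorbed by the divisor bound. We give a direct proof of the case that we need.

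\subsection{Sieve results}
We recall the linear sieve \cite[Chapters 11 and 12]{FI}.

\begin{proposition}\label{lin}
Fix $0<u<v$ and $D\ge2v$, and let $\mathcal P$ be the set of primes with $u<\ell(p)\le v$. Put $\lambda_d^+=\mu(d)$ (resp.\ $\lambda^-_d=\mu(d)$) if $d=p_1\cdots p_s$ with $p_1>\dots>p_s$ in $\mathcal P$ and $\ell(p_1\cdots p_{i-1}p_i^3)<D$ for all odd (resp.\ even) $i\le s$. Put $\lambda^\pm_d=0$ otherwise. These weights vanish unless $\ell(d)<D$, and
$$
\sum_{d\mid n}\lambda_d^-\le\one(n\text{ has no factor in }\mathcal P)\le\sum_{d\mid n}\lambda_d^+ .
$$
With an absolute implied constant, we have
$$
\sum_d\frac{\lambda_d^\pm}d=\frac uv\bigl(1+O(e^{-D/v})\bigr)+o(1).
$$
If $D=2v$, then $\sum_d\lambda_d^+/d\le e^\gamma u/v+o(1)$.
\end{proposition}

We call $\lambda^\pm$ the weights with parameters $(u,v,D)$. If $D=D'+D''$ with $D',D''\ge0$, every $d$ in the support of $\lambda^+$ can be written as
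\begin{equation}\label{wf}
d=d'd'',\qquad \ell(d')\le D',\quad \ell(d'')\le D''.
\end{equation}
Indeed $\ell(p_1\cdots p_{i-1}p_i^2)<D$ for every $i$, so each successive $p_i$ fits into one of the two factors. This observation is due to Iwaniec.

Let $\omega$ be Buchstab's function: $\omega(s)=1/s$ on $[1,2]$ and $(s\omega(s))'=\omega(s-1)$ for $s>2$. The classical formula for integers free of small prime factors \cite[Chapter III.6]{Te} and partial summation give the next statement.

\begin{proposition}\label{buch}
We have $\omega(s)=e^{-\gamma}+O(e^{-s})$. Let $w$ be a fixed Lipschitz function with compact support in $[t_0,\infty[$, and fix $u_0>0$. Uniformly for $u\ge u_0$, $v\ge0$ and $v+2u\le t_0$, we have
$$
\sum_l\frac{\zz_u(l)}l\,w\bigl(v+\ell(l)\bigr)=\frac1u\int w(t)\,\omega\Bigl(\frac{t-v}u\Bigr)dt+o(1).
$$
\end{proposition}

We shall also use the inequality
\begin{equation}\label{47}
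\omega(s)\le4/7\qquad(s\ge2).
\end{equation}
On $[2,3]$ it follows from $s\omega(s)=1+\log(s-1)\le\frac47s+\log\frac74-\frac47\le\frac47s$. The differential equation extends it to all $s\ge 3$.

\subsection{The spectral gap}
Let $\HH$ be the hyperbolic plane, with distance $d(\cdot,\cdot)$. The disc $B(z,\rho)$ has area $V(\rho)=2\pi(\cosh\rho-1)$.

\begin{proposition}\label{gap}
Let $\rho_0\ge1$, and let $T\Phi(z)$ be the integral of $\Phi$ over $B(z,\rho_0)$. On the orthogonal complement of the constants in $L^2(\Gamma_0(q)\backslash\HH)$, the operator $T$ has norm $\ll\rho_0e^{3\rho_0/4}$, uniformly in $q$.
\end{proposition}

\begin{proof}
By Selberg's theorem, the spectrum of the Laplacian on this space lies in $[3/16,\infty[$ (see \cite[Chapter 11]{Iw}). Thus it consists of numbers $s(1-s)$ with $1/2\le\Re s\le3/4$. At such a point of the spectrum, $T$ acts as multiplication by the integral of $(\Im z)^s$ over $B(i,\rho_0)$ (see \cite[Chapters 1 and 7]{Iw}). For $z=x+iy$ in this disc we have $x^2\le2y\cosh\rho_0$. Hence the integral is
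$$
\ll e^{\rho_0/2}\int_{e^{-\rho_0}}^{e^{\rho_0}}y^{\Re s-3/2}\,dy\ll\rho_0e^{3\rho_0/4}.\qedhere
$$
\end{proof}

\section{Analytic preparation}

In this section and the next, $\eta$, $R$, $Q$ are as in Theorem \ref{dist}, $N$ is large, and implied constants may depend on $\eta$. Put $K:=\lfloor N/R\rfloor$. Then
\begin{equation}\label{sizes}
N^\eta/2\le K\le N^{1-\eta},\qquad Q^2\le N^{1-\eta},\qquad Q^4/K\le2N^{1-\eta}.
\end{equation}
The symbol $\Av$ denotes an average over integer variables running through $[1,K]$. For an element
$$
g=\begin{pmatrix}y&a\\ b&r\end{pmatrix}\quad\text{of}\quad G:=SL_2(\Z),
$$
we write
$$
y_{jk}:=(1,j)\,g\,(1,k)^{\mathrm t}=y+ka+jb+jkr,
$$
and we define two norms by
\begin{align*}
\|g\|_1^2&:=(y/K)^2+a^2+b^2+(Kr)^2=2\cosh d\bigl(g(i/K),iK\bigr),\\
\|g\|_2^2&:=y^2+(Ka)^2+(b/K)^2+r^2=2\cosh d\bigl(g(i/K),i/K\bigr).
\end{align*}

\subsection{Lemmas on lattice points and kernels}

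\begin{lemma}\label{count}
For either norm and for $1\le X\ll N$, the number of $g\in G$ of norm at most $X$ is $\ll(X^2+XK)N^{o(1)}$.
\end{lemma}

\begin{proof}
We count solutions of $x_1x_2-x_3x_4=\pm1$ with $|x_1|,|x_2|\le X$, $|x_3|\le X/K$ and $|x_4|\le XK$. There are $O(XK)$ solutions with $x_3x_4=0$. For the others, choose $x_1,x_2$ and use the divisor bound.
\end{proof}

Define the radii $\rho_0$ and $\rho$ by
$$
e^{\rho_0}=N^{\eta/4},\qquad e^{2\rho+\rho_0}=e^{10}N^2 .
$$
Let $\kappa_2(d(z,z'))$ be the area of $B(z,\rho)\cap B(z',\rho)$. Let $\kappa_3(d(z,z'))$ be the measure of the set of $(z_1,z_2)\in\HH^2$ such that
$$
d(z,z_1)\le\rho,\qquad d(z_1,z_2)\le\rho_0,\qquad d(z_2,z')\le\rho .
$$
Finally put $W(g):=\kappa_3\bigl(d(g(i/K),iK)\bigr)\ge0$.

\begin{lemma}\label{kernel}
We have $\kappa_2(d)\ll e^{\rho-d/2}$, and $\kappa_2(d)=0$ for $d>2\rho$. The weight $W(g)$ is at least $1$ when $\|g\|_1^2\le112N^2$, and it vanishes unless $\|g\|_1\ll N$. Moreover
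$$
W(g)\ll\frac{N^{1+\eta/4}}{\|g\|_1},\qquad\sum_{g\in G}W(g)\ll N^{2+\eta/4+o(1)}.
$$
\end{lemma}

\begin{proof}
Let $d=d(z,z')$, and let $m$ be the midpoint of $z$ and $z'$. The identity
$$
\cosh d(x,z)+\cosh d(x,z')=2\cosh(d/2)\cosh d(x,m)
$$
shows that the intersection of the two discs lies in a disc of area at most $2\pi\cosh\rho/\cosh(d/2)$. This bounds $\kappa_2$.

Radial convolutions commute, so $\kappa_3$ is the convolution of $\kappa_2$ with the characteristic function of a disc of radius $\rho_0$. Hence
$$
\kappa_3(d)\ll e^{\rho_0}e^{\rho-(d-\rho_0)/2}\ll N^{1+\eta/4}e^{-d/2}.
$$
This bounds $W(g)$, and Lemma \ref{count} then bounds its sum. The assertions on the supports follow from the triangle inequality.

If $2\cosh d\le112N^2$, then $d\le2\rho+\rho_0-4$. Cut the geodesic from $z$ to $z'$ into three consecutive pieces of lengths at most $\rho-1$, $\rho_0-2$ and $\rho-1$. Letting $z_1,z_2$ run over the unit discs around the two cuts, we get $\kappa_3(d)\ge V(1)^2\ge1$.
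\end{proof}

\subsection{Four congruences on $SL_2(\Z)$}
Let $\psi(q):=q\prod_{p\mid q}(1+1/p)$. Let $\mathcal Q$ be the set of arrays $\mathbf q=(q_{\mu\nu})_{1\le\mu,\nu\le2}$ of pairwise coprime integers in $[1,Q]$. For $\mathbf q\in\mathcal Q$ put $q=\prod q_{\mu\nu}$ and
$$
E(\mathbf q):=\Av_{j_1,j_2,k_1,k_2}\ \sum_{g\in G}W(g)\prod_{\mu,\nu}\one(q_{\mu\nu}\mid y_{j_\mu k_\nu})-\frac M{\psi(q)},
$$
where $M:=6V(\rho)^2V(\rho_0)/\pi$.

\begin{proposition}\label{four}
We have $\sum_{\mathbf q\in\mathcal Q}|E(\mathbf q)|\ll N^{2-\eta/16+o(1)}$.
\end{proposition}

\begin{proof}
The group $G$ acts transitively on the projective line $\mathbb P$ over $\Z/q\Z$, which has $\psi(q)$ points. The quotient $G\backslash(\HH\times\mathbb P)$ is $\Gamma_0(q)\backslash\HH$, of area $\pi\psi(q)/3$. Define $v(\mathbf k),v'(\mathbf j)\in\mathbb P$ by
$$
v(\mathbf k)\equiv(1:k_\nu)\bmod q_{1\nu}q_{2\nu},\qquad v'(\mathbf j)\equiv(-j_\mu:1)\bmod q_{\mu1}q_{\mu2}.
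$$
The four conditions $q_{\mu\nu}\mid y_{j_\mu k_\nu}$ together say that $gv(\mathbf k)=v'(\mathbf j)$.

For $(z_0,v_0)\in\HH\times\mathbb P$, consider the $G$-invariant function
$$
\Phi_{z_0,v_0}(z,v):=\frac12\sum_{g\in G}\one\bigl(d(z,gz_0)\le\rho\bigr)\one(v=gv_0).
$$
By unfolding, its integral over the quotient is $V(\rho)$, and
\begin{equation}\label{unfold}
\begin{split}
2\langle\Phi_{z_1,v_1},\Phi_{z_2,v_2}\rangle&=\sum_{gv_1=v_2}\kappa_2\bigl(d(gz_1,z_2)\bigr),\\
2\langle T\Phi_{z_1,v_1},\Phi_{z_2,v_2}\rangle&=\sum_{gv_1=v_2}\kappa_3\bigl(d(gz_1,z_2)\bigr).
\end{split}
\end{equation}
Put $\Phi_{\mathbf q}:=\Av_{\mathbf k}\Phi_{i/K,v(\mathbf k)}$ and $\Psi_{\mathbf q}:=\Av_{\mathbf j}\Phi_{iK,v'(\mathbf j)}$. The first term in the definition of $E(\mathbf q)$ is $2\langle T\Phi_{\mathbf q},\Psi_{\mathbf q}\rangle$, and the projections onto the constants contribute exactly $M/\psi(q)$. By Proposition \ref{gap},
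$$
E(\mathbf q)\ll\rho_0e^{3\rho_0/4}\|\Phi_{\mathbf q}\|\,\|\Psi_{\mathbf q}\| .
$$
The matrix $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ sends $i/K$ to $iK$ and $(1:j)$ to $(-j:1)$. So $\Psi_{\mathbf q}$ is the function $\Phi$ attached to the transposed array. Since $e^{2\rho+3\rho_0/4}\ll N^{2-\eta/16}$, the Cauchy--Schwarz inequality reduces the proposition to
\begin{equation}\label{flat}
\sum_{\mathbf q\in\mathcal Q}\|\Phi_{\mathbf q}\|^2\ll e^{2\rho}N^{o(1)}.
\end{equation}

The equality $gv(\mathbf k)=v(\mathbf k')$ means that, for $\nu=1,2$, the product $q_{1\nu}q_{2\nu}$ divides
$$
e_\nu:=(b+rk_\nu)-k'_\nu(y+ak_\nu).
$$
The number of possible pairs $(q_{1\nu},q_{2\nu})$ is $N^{o(1)}$ if $e_\nu\ne0$, and at most $Q^2$ if $e_\nu=0$. We restrict to $\|g\|_2\le X\ll N$ and distinguish three cases. In each we count the pairs $(g,\mathbf q)$, on average over $\mathbf k$ and $\mathbf k'$.

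\smallskip
\noindent$\bullet$ {\it Case 1: $e_1e_2\ne0$.} By Lemma \ref{count}, the count is $\ll(X^2+XK)N^{o(1)}$.

\smallskip
\noindent$\bullet$ {\it Case 2: exactly one $e_\nu$ vanishes.} The vector $g(1,k_\nu)^{\mathrm t}$ is primitive, so it equals $\pm(1,k'_\nu)^{\mathrm t}$. Given $k_\nu$ and $k_\nu'$, the matrix $g$ is then determined by this sign and by $a$, and $|a|\le X/K$. The count is $\ll Q^2(1+X/K)N^{o(1)}$.

\smallskip
\noindent$\bullet$ {\it Case 3: $e_1=e_2=0$.} As before, there are $O(1+X/K)$ matrices for given $k_1,k_1'$. The matrix and $k_2$ then determine $k_2'$. The count is $\ll Q^4K^{-1}(1+X/K)$.

\smallskip
By \eqref{unfold} and Lemma \ref{kernel}, each $g$ has weight $\ll e^\rho/\|g\|_2$, and only $\|g\|_2\ll e^\rho$ occurs. Summing over dyadic $X$ gives
$$
\sum_{\mathbf q\in\mathcal Q}\|\Phi_{\mathbf q}\|^2\ll e^\rho N^{o(1)}\bigl(e^\rho+K+Q^2+Q^4/K\bigr).
$$
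Now \eqref{flat} follows from \eqref{sizes}, because $e^\rho\ge N^{1-\eta/8}$.
\end{proof}

\section{Proof of Theorem \ref{dist}}\label{proofdist}

\subsection{Elimination of the coefficients}
For $y\in\Z$ put
$$
H(y):=\sum_{q\le Q}c_q\Bigl(\one(q\mid y)-\frac1{\psi(q)}\Bigr).
$$
When $c_q\ne0$ we have $1/\psi(q)=(1+O(N^{-\eta}))/q$, and trivially $\sum_{r\sim R}|S(r)|\ll N^2$. Hence, for suitable signs $\xi_r$ supported on $r\sim R$, the sum in Theorem \ref{dist} equals $\Sigma+O(N^{2-\eta}\log N)$, where
$$
\Sigma:=\sum_r\xi_r\sum_{ab\equiv-1\bmod r}\alpha_a\beta_b\,H\Bigl(\frac{ab+1}r\Bigr)=\sum_{g\in G}\xi_r\alpha_a\beta_bH(y).
$$
We replace $g$ by $\left(\begin{smallmatrix}1&j\\0&1\end{smallmatrix}\right)g\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$ and average over $j$ and $k$. This gives
$$
\Sigma=\sum_{g\in G}\xi_r\Av_{j,k}\alpha_{a+jr}\,\beta_{b+kr}\,H(y_{jk}).
$$
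Only matrices with $r\sim R$ and $|a|,|b|\le2N$ contribute. There are $O(N^2)$ of them. They satisfy $|y|/K\le10N$ and $Kr\le2N$, so $\|g\|_1^2\le112N^2$ and $W(g)\ge1$.

Two applications of the Cauchy--Schwarz inequality show that the fourth power of the inner average is at most
$$
\Box(g):=\Av_{j_1,j_2,k_1,k_2}\ \prod_{\mu,\nu}H(y_{j_\mu k_\nu}).
$$
This quantity is non-negative for every $g\in G$. By H\"older's inequality,
\begin{equation}\label{holder}
\Sigma^4\ll N^6\sum_{g\in G}W(g)\,\Box(g).
\end{equation}
We expand the four functions $H$. The last sum becomes $\Sigma_1+\Sigma_2$, where $\Sigma_1$ collects the arrays $(q_{\mu\nu})$ with pairwise coprime entries and $\Sigma_2$ collects the others.

\subsection{Coprime moduli}
Expand $\prod\bigl(\one(q_{\mu\nu}\mid y_{j_\mu k_\nu})-1/\psi(q_{\mu\nu})\bigr)$ into sixteen terms. In each of them we use the definition of $E$, with $q_{\mu\nu}$ replaced by $1$ when the factor $1/\psi(q_{\mu\nu})$ has been chosen. Since $\psi$ is multiplicative, the sixteen main terms are $\pm M/\psi(q)$, and they cancel. The sum over each replaced modulus costs $O(\log N)$. Proposition \ref{four} gives
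\begin{equation}\label{S1}
\Sigma_1\ll N^{2-\eta/16+o(1)}.
\end{equation}

\subsection{Moduli with a common factor}
Put
$$
H^*(y;e):=\sum_{q\le Q,\ e\mid q}\Bigl(\one(q\mid y)+\frac1q\Bigr).
$$
We always have $H^*(y;1)\le2Q$. On the support of $W$ we have $y_{jk}\ll N^2$, and for a non-zero $y$ of this size
\begin{equation}\label{Hstar}
H^*(y;e)\ll N^{o(1)}\bigl(\one(e\mid y)+1/e\bigr).
\end{equation}

We first treat the terms where some $y_{j_\mu k_\nu}$ vanishes, say $y_{j_1k_1}=0$. Then $a+j_1r$ and $b+k_1r$ are $\pm1$ and $\mp1$. For given $j_1,k_1$, the matrix $g$ is determined by $r$ and a sign, and $\|g\|_1\ge\max(1,K|r|)$. By Lemma \ref{kernel}, the sum of $W(g)$ over these matrices is $\ll N^{1+\eta/4}$. Also
$$
y_{j_1k_2}=\pm(k_2-k_1),\qquad y_{j_2k_1}=\mp(j_2-j_1).
$$
So the average of $\prod H^*(y_{j_\mu k_\nu};1)$ over $j_2,k_2$ is $\ll Q^2(1+Q/K)^2N^{o(1)}$. By \eqref{sizes}, these terms contribute $\ll N^{2-3\eta/4+o(1)}$ to $\Sigma_2$.

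Now suppose that none of the four integers $y_{j_\mu k_\nu}$ vanishes. A prime dividing two of the moduli exceeds $N^\eta$, and each of the four integers has $O(1)$ prime factors of this size. By \eqref{Hstar}, the sum over the moduli is
$$
\ll N^{o(1)}\bigl(N^{-\eta}+\one(\text{two of the $y_{j_\mu k_\nu}$ share a prime $p>N^\eta$})\bigr).
$$
By symmetry, suppose that the two integers are $y_{j_1k_\nu}$ and $y_{j_2k_{\nu'}}$. Fix $g$ and all indices except $j_2$. There are $O(1)$ possible primes $p$. The polynomial $j\mapsto y_{jk}=(y+ka)+j(b+kr)$ has coprime coefficients, so each $p$ allows at most $K/p+1$ values of $j_2$. The average of the last display is therefore $\ll N^{-\eta+o(1)}$. With the bound for $\sum W(g)$ in Lemma \ref{kernel}, we conclude that
\begin{equation}\label{S2}
\Sigma_2\ll N^{2-3\eta/4+o(1)}.
\end{equation}

Inserting \eqref{S1} and \eqref{S2} into \eqref{holder} gives $\Sigma\ll N^{2-\eta/64+o(1)}$. This proves Theorem \ref{dist}.\qed

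\section{Proof of Theorem \ref{main}}

If the theorem were false, there would be a sequence of counterexamples with
$$
N\to\infty,\qquad|\A||\B|=N^{2-o(1)}.
$$
We work along such a sequence. For an arithmetic function $\Phi$ we write
$$
\E\,\Phi(n):=\frac1{|\A||\B|}\sum_{a\in\A}\sum_{b\in\B}\Phi(ab+1),\qquad\E^*\Phi(n):=\frac1{N^2}\sum_{n\le N^2}\Phi(n).
$$
It is enough to prove that
\begin{equation}\label{goal}
\liminf\ \E\sum_{p\mid n,\ \ell(p)>1.31}\ell(p)\ge0.0046 .
\end{equation}
Indeed the inner sum is at most $2+o(1)$, so it is then non-empty for a proportion at least $0.0023-o(1)$ of the pairs, which is a contradiction.

\subsection{Divisors without small prime factors}
Let $n_\eps$ be the largest divisor of $n$ with $\zz_\eps(n_\eps)=1$. The number of pairs $a,b\le N$ for which $(ab+1)_\eps$ is not squarefree is $\ll N^{2-\eps+o(1)}$, by the divisor bound. So these pairs have proportion $o(1)$, and the same holds for $\E^*$. The divisor sums below are bounded independently of $N$, and we may therefore assume in them that $n_\eps$ is squarefree. Similarly, in sums of reciprocals of integers with $\zz_\eps=1$, conditions of coprimality may be dropped at a cost $o(1)$.

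We call a function $f$ \emph{regular} if there are $\eps>0$ and bounded Riemann integrable functions $f_s$ on $[\eps,2]^s$, all independent of $N$, such that
$$
f(d)=f_s\bigl(\ell(p_1),\dots,\ell(p_s)\bigr)\quad\text{for }d=p_1\cdots p_s\le N^2,\ \ p_1>\dots>p_s>N^\eps,
$$
and $f(d)=0$ for all other $d$. The weights of Proposition \ref{lin} are regular, and products and convolutions of regular functions, restricted to squarefree $d\le N^2$, are regular. We call $f$ \emph{admissible} if it is regular and if, for some fixed $\eta>0$, every $d$ in its support can be written as
\begin{equation}\label{adm}
d=rq,\qquad\ell(r)\le1-\eta,\qquad\ell(r)+4\ell(q)\le2-\eta .
\end{equation}

\begin{lemma}\label{stat}
If $f$ is admissible, both $\E\sum_{d\mid n}f(d)$ and $\E^*\sum_{d\mid n}f(d)$ are equal to $\sum_df(d)/d+o(1)$.
\end{lemma}

\begin{proof}
For $\E^*$ this is clear, since $d\le N^{5/4}$. For $\E$, fix $s$. Let $\Omega\subset[\eps,2]^s$ be the compact set of points whose coordinates split into two groups satisfying the inequalities of \eqref{adm}. We may suppose that $f_s$ vanishes outside $\Omega$ and outside the region $t_1>\dots>t_s$.

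Let $C=I_1\times\dots\times I_s$ be a cube in $[\eps,2]^s$, of side at most $\eta/(8s)$, which meets $\Omega$. One and the same splitting satisfies the inequalities on all of $C$, with $\eta/2$ in place of $\eta$. We may suppose that the first group is non-empty, since otherwise the two groups can be exchanged. Let $\xi_r$ and $c_q$ count the tuples of primes with $\ell(p_i)\in I_i$, in the first and second group, whose products are $r$ and $q$. These coefficients are at most $s!$.

Take for $\alpha,\beta$ the characteristic functions of $\A,\B$. Apply Theorem \ref{dist} on dyadic ranges of $r$, and then Proposition \ref{LS}, both with the parameter $\min(\eps,\eta)/2$. The errors save a power of $N$, so they are $o(|\A||\B|)$. By Mertens' theorem,
$$
\E\,\#\{(p_1,\dots,p_s):\ \ell(p_i)\in I_i,\ p_1\cdots p_s\mid n\}=\int_C\frac{dt_1\cdots dt_s}{t_1\cdots t_s}+o(1).
$$
The left side is a positive measure as a function of $C$. We may therefore approximate $f_s$ from above and below by step functions on such cubes. Thus the contribution of $f_s$ tends to $\int f_s\,dt/(t_1\cdots t_s)$, which is also the limit of its contribution to $\sum f(d)/d$.
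\end{proof}

\subsection{The small primes}

\begin{lemma}\label{cheb}
For $0<\eps<1/2$ we have
\begin{equation}\label{large}
\E\sum_{p\mid n,\ \ell(p)>1-\eps}\ell(p)\ge1-o(1)
\end{equation}
and
\begin{equation}\label{dust}
\E\,|2-\ell(n_\eps)|\le\eps+o(1).
\end{equation}
The inequality \eqref{dust} also holds for $\E^*$.
\end{lemma}

\begin{proof}
We begin with the argument of \cite{SaSt}, which is of the same kind as Gallagher's larger sieve. Let $\pi_\A(m)$ be the proportion of pairs $(a,a')\in\A^2$ with $a\equiv a'\bmod m$, and define $\pi_\B(m)$ likewise. The map $u\mapsto-u^{-1}$ permutes the reduced classes modulo $m$. Hence $\E\,\one(m\mid n)\le(\pi_\A(m)+\pi_\B(m))/2$.

Fix $0<\eta<1/2$. Separating $a=a'$ from $0<|a-a'|<N$, we find
$$
\sum_{p\le N^{1-\eta}}\ \sum_{\nu\ge1,\ p^\nu\le N^2+1}\ell(p)\,\pi_\A(p^\nu)\le1+\frac{3N^{1-\eta}}{|\A|}=1+o(1),
$$
and the same holds for $\B$. Therefore
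\begin{equation}\label{ss}
\E\,\ell(n/n_{1-\eta})\le1+o(1).
\end{equation}
We also have $\ell(n)\le2+o(1)$, while $\prod_{a\in\A}a\ge|\A|!$ and $\prod_{b\in\B}b\ge|\B|!$. It follows that $\E\,|2-\ell(n)|=o(1)$. Together with \eqref{ss} for $\eta=\eps$, this proves \eqref{large}.

By Lemma \ref{stat}, the primes with $\eps<\ell(p)\le1-\eta$ contribute at least $1-\eta-\eps-o(1)$ to the left side of \eqref{ss}. Hence $\E\,\ell(n/n_\eps)\le\eps+\eta+o(1)$. Since $\eta$ is arbitrary, \eqref{dust} follows. For $\E^*$ it is a consequence of Mertens' theorem.
\end{proof}

\subsection{The primes close to $N$}

\begin{lemma}\label{near}
For $0<\eta<1/100$ we have, with an absolute implied constant,
$$
\limsup\ \E\,\#\{p\mid n:\ |\ell(p)-1|\le\eta\}\ll\eta .
$$
\end{lemma}

\begin{proof}
An integer $n\le N^2+1$ has at most two such prime factors, so it suffices to bound the proportion of $n$ having one. Put $\eps=\eta^2$. By \eqref{dust}, we may suppose $|2-\ell(n_\eps)|\le\eta$. We may also suppose that $n$ has a prime factor $p_0$ with $3\eta<\ell(p_0)\le1/10$. Indeed, Lemma \ref{stat} and the upper bound sieve with parameters $(3\eta,1/10,1/5)$ show that the exceptions have proportion $O(\eta)+o(1)$.

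Then $n_\eps=mp$, where $m$ belongs to the set $\mathcal M$ of integers with $\zz_\eps(m)=1$ and $|\ell(m)-1|\le2\eta$ which have such a factor $p_0$. Take $\lambda^+$ with parameters $(\eps,1/20,1/10)$. The function
$$
\sum_{m\in\mathcal M,\ m\mid n_\eps}\ \sum_{e\mid n_\eps/m}\lambda_e^+
$$
is non-negative, and it is at least $1$ for our $n$. The moduli $me$ satisfy \eqref{adm} with $r=m/p_0$ and $q=p_0e$. By Lemma \ref{stat} and Propositions \ref{lin} and \ref{buch}, its mean is $\ll(\eta/\eps)\eps+o(1)$.
\end{proof}

\subsection{Switching divisors}
We now consider divisors $k$ of $n$ larger than $N$. Sums of Type I in $k$ are reached through the complementary divisor.

\begin{lemma}\label{switch}
Let $0<\eta<1/10$, $0<\sigma\le\eta/4$ and $1+\eta\le t_0<3/2$. Let $w\ge0$ be a Lipschitz function supported in $[t_0,3/2]$. Let $f$ be regular, with $|f|\le\zz_\sigma$, and suppose that every $d$ in its support can be written as
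$$
d=d'd'',\qquad\ell(d')\le t_0-1-\eta,\qquad\ell(d'')\le1/4-\eta .
$$
Then the function
$$
\Phi(n):=\sum_{k\mid n}w(\ell(k))\,\zz_\sigma(k)\sum_{d\mid k}f(d)
$$
satisfies $\limsup|\E\,\Phi-\E^*\Phi|\ll\|w\|_\infty\,\sigma^{-2}e^{-\eta/(2\sigma)}$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $0<\eps<\sigma$. Write $n_\eps=mk$, and let $\Phi_1$ be obtained from $\Phi$ on replacing $w(\ell(k))$ by $w(2-\ell(m))$. The integer $n$ has $O_\sigma(1)$ divisors with $\zz_\sigma=1$. Hence
$$
|\Phi(n)-\Phi_1(n)|\ll_{\sigma,w}|2-\ell(n_\eps)|.
$$
By \eqref{dust}, both means of this difference are $O_{\sigma,w}(\eps)+o(1)$.

Write $k=dl$, and enclose $\zz_\sigma(l)$ between the two sieves with parameters $(\eps,\sigma,\eta/2)$. We obtain $|\Phi_1-\Phi_2|\le\Phi_3$, where
\begin{align*}
\Phi_2(n)&:=\sum_{mde\mid n_\eps}w(2-\ell(m))\,f(d)\,\lambda_e^+,\\
\Phi_3(n)&:=\sum_{mde\mid n_\eps}w(2-\ell(m))\,|f(d)|\,(\lambda_e^+-\lambda_e^-).
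\end{align*}
The moduli $mde$ satisfy \eqref{adm} with $r=md'$ and $q=d''e$. By Lemma \ref{stat}, $\E\,\Phi_2-\E^*\Phi_2=o(1)$. By the same lemma and Proposition \ref{lin}, both means of $\Phi_3$ are
$$
\ll\|w\|_\infty\cdot\frac1\eps\cdot\frac1\sigma\cdot\frac\eps\sigma\,e^{-\eta/(2\sigma)}+o(1),
$$
where the three factors after $\|w\|_\infty$ come from the sums over $m$, $d$ and $e$. Let $N\to\infty$, and then $\eps\to0$.
\end{proof}

\subsection{The primes greater than $N$}
With $\log_+x=\max(0,\log x)$, define
$$
C(t):=\begin{cases}
\dfrac47\Bigl(\dfrac3{2-t}+\dfrac1{2(5-4t)}\log_+^3\dfrac{3(t-1)}{5-4t}\Bigr)&\text{if }1<t\le6/5,\\[3mm]
\dfrac2{t-3/4}&\text{if }6/5<t<3/2.
\end{cases}
$$

\begin{proposition}\label{local}
Let $1<t<3/2$ and $\tau>0$. If $\eta>0$ is small enough in terms of $t$ and $\tau$, every Lipschitz function $w\ge0$ supported in $[t-\eta,t+\eta]$ satisfies
$$
\limsup\ \E\sum_{p\mid n}w(\ell(p))\le(C(t)+\tau)\int w .
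$$
\end{proposition}

\begin{proof}
We shall construct a function $\Lambda\ge0$ equal to $1$ on the primes greater than $N$. Then $\sum_{p\mid n}w(\ell(p))$ is at most
$$
\Phi(n):=\sum_{k\mid n}w(\ell(k))\Lambda(k),
$$
and
$$
\E^*\Phi=\sum_k\frac{w(\ell(k))\Lambda(k)}k+o(1).
$$
We apply Lemma \ref{switch} with $t_0=t-\eta$. The parameter $\sigma$ tends to $0$ after $N\to\infty$, with $\eta$ and $w$ fixed.

\smallskip
\noindent$\bullet$ {\it Case 1: $t>6/5$.} Put $D=t-3/4-3\eta$. Take $\lambda^+$ with parameters $(\sigma,D/2,D)$, and let $\Lambda(k)=\zz_\sigma(k)\sum_{d\mid k}\lambda_d^+$. By \eqref{wf}, Lemma \ref{switch} applies with $f=\lambda^+$. By Propositions \ref{buch} and \ref{lin},
\begin{align*}
\E^*\Phi&=\frac{e^{-\gamma}}\sigma\Bigl(\int w\Bigr)\sum_d\frac{\lambda^+_d}d+O_w\bigl(\sigma^{-2}e^{-1/(2\sigma)}\bigr)+o(1)\\
&\le\frac2D\int w+O_w\bigl(\sigma^{-2}e^{-1/(2\sigma)}\bigr)+o(1).
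\end{align*}
Letting $\sigma\to0$ proves the proposition in this case.

\smallskip
\noindent$\bullet$ {\it Case 2: $t\le6/5$.} Put
$$
\theta_0=t-1-2\eta,\quad\theta_1=t-1+2\eta,\quad\theta_2=\frac{2-t}3-\eta,\quad\zeta=\theta_2-\theta_1 .
$$
These numbers are positive for small $\eta$. We say that $k$ is \emph{of Type II} if it has a divisor $q$ with $\theta_1<\ell(q)\le\theta_2$. If also $\ell(k)\le t+\eta$, then $k$ satisfies \eqref{adm} with $r=k/q$, because
$$
\ell(r)\le1-\eta,\qquad\ell(k)+3\ell(q)\le2-2\eta .
$$

Call a prime \emph{small} if $\ell(p)\le\min(\zeta,\theta_1)$, and \emph{medium} if $\zeta<\ell(p)\le\theta_0$. Put $\Lambda(k)=0$ if $k$ has a small prime factor, or a prime factor with $\theta_1<\ell(p)\le\theta_2$. Otherwise put
$$
\Lambda(k)=1-j+\binom j2=\frac{(j-1)(j-2)}2\ge0,
$$
where $j$ is the number of medium prime factors of $k$.

We first compare $\E\,\Phi$ with $\E^*\Phi$. Let $\sigma<\min(\zeta,\theta_1)$. Put $f(d)=\mu(d)\zz_\sigma(d)$ if $d=d_1d_2$, where $d_1$ is composed of small primes, $d_2$ is a product of at most two medium primes, and
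\begin{equation}\label{trunc}
\ell\bigl(d_1P^+(d_2)\bigr)\le\theta_1\qquad(\text{with }P^+(1)=1).
\end{equation}
Put $f(d)=0$ otherwise. Lemma \ref{switch} applies to $f$, with $d''=d_1P^+(d_2)$ and $d'=d/d''$, since $\theta_0=t_0-1-\eta$ and $\theta_1\le1/4-\eta$.

Suppose that $k$ is squarefree and not of Type II. Then \eqref{trunc} holds automatically for the divisors $d_1d_2$ of $k$. If it failed, we could start from $P^+(d_2)$ and multiply by the primes of $d_1$ one at a time. Each step increases $\ell$ by at most $\zeta$, so we would meet a divisor $q$ with $\theta_1<\ell(q)\le\theta_2$. The sums over $d_1$ and $d_2$ therefore separate, and
$$
\zz_\sigma(k)\sum_{d\mid k}f(d)=\Lambda(k).
$$
Consequently the function
$$
k\longmapsto\mu^2(k)\,w(\ell(k))\Bigl(\Lambda(k)-\zz_\sigma(k)\sum_{d\mid k}f(d)\Bigr)
$$
is admissible. We apply Lemma \ref{stat} to it and Lemma \ref{switch} to $f$. As $\Lambda$ does not depend on $\sigma$, we may let $\sigma\to0$, and we get $\E\,\Phi=\E^*\Phi+o(1)$.

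It remains to bound $\sum w(\ell(k))\Lambda(k)/k$, which we do by Proposition \ref{buch} and \eqref{47}. We omit the terms $o(1)$. The integers $k$ having a prime factor with $\theta_0<\ell(p)\le\theta_1$ contribute $O_t(\eta)\int w$. Indeed $\Lambda(k)\ll_t1$, the integer $k$ has no small prime factor, and the sum of $1/p$ over these primes is $O_t(\eta)$.

In the other $k$ with $\Lambda(k)\ne0$, every prime factor is medium or exceeds $N^{\theta_2}$. Those with $j=0$ contribute at most $\frac4{7\theta_2}\int w$. For $j\ge1$ and $k$ squarefree, $\Lambda(k)$ is the number of factorizations $k=p_1p_2p_3l$ in which $p_1>p_2>p_3$ are medium and all prime factors of $l$ exceed $p_3$. Here $\ell(l)\ge t-\eta-3\theta_0\ge2\ell(p_3)$, so \eqref{47} applies. These $k$ contribute at most
$$
\frac47\Bigl(\int w\Bigr)\sum_{p_1>p_2>p_3\text{ medium}}\frac1{p_1p_2p_3\,\ell(p_3)}\le\frac47\cdot\frac{\log_+^3(\theta_0/\zeta)}{6\zeta}\int w .
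$$
As $\eta\to0$, we have $\theta_0\to t-1$, $\theta_2\to(2-t)/3$ and $\zeta\to(5-4t)/3$. The total coefficient of $\int w$ thus tends to $C(t)$.
\end{proof}

\subsection{End of the proof}
Fix a small $\eta>0$. Let $\phi$ be a Lipschitz function supported in $[1+\eta/2,\,1.31+\eta]$, with $0\le\phi(t)\le t$, and with $\phi(t)=t$ on $[1+\eta,1.31]$. Cover its support by finitely many short open intervals on which Proposition \ref{local} applies, and use a partition of unity. The function $C$ is bounded, and it is continuous except at $6/5$. Letting $\tau$ and the lengths of the intervals tend to $0$, we obtain
$$
\limsup\ \E\sum_{p\mid n}\phi(\ell(p))\le\int\phi(t)C(t)\,dt .
$$
With \eqref{large} and Lemma \ref{near}, and on letting $\eta\to0$, this gives
\begin{equation}\label{last}
\liminf\ \E\sum_{p\mid n,\ \ell(p)>1.31}\ell(p)\ge1-\int_1^{1.31}t\,C(t)\,dt .
\end{equation}

The integral has three parts. The first is
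$$
\frac47\int_1^{6/5}\frac{3t}{2-t}\,dt=\frac47\Bigl(6\log\frac54-\frac35\Bigr)<0.4223 .
$$
In the second, which comes from $\log_+^3$, we use $t\le6/5$ and substitute $x=3(t-1)/(5-4t)$. Since $3+4x\ge5x$ for $x\le3$, this part is at most
$$
\frac{24}{35}\int_1^3\frac{\log^3x}{2(3+4x)}\,dx\le\frac{24}{35}\cdot\frac{\log^43}{40}<0.0250 .
$$
The third is
$$
\int_{6/5}^{1.31}\frac{2t}{t-3/4}\,dt=0.22+\frac32\log\frac{56}{45}<0.5481 .
$$
Their sum is less than $0.9954$. So \eqref{last} implies \eqref{goal}, and Theorem \ref{main} is proved.\qed

\begin{thebibliography}{99}

\bibitem{Fo} \'E. Fouvry, \emph{On the greatest prime factor of $ab+1$}, arXiv:1311.1161.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. 57, 2010.

\bibitem{GM} L. Grimmelt and J. Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, arXiv:2505.00493.

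\bibitem{Ha} G. Harman, \emph{Prime-Detecting Sieves}, Princeton University Press, 2007.

\bibitem{Ho} C. Hooley, \emph{On the greatest prime factor of a quadratic polynomial}, Acta Math. 117 (1967), 281--299.

\bibitem{Iw} H. Iwaniec, \emph{Spectral Methods of Automorphic Forms}, 2nd ed., Grad. Stud. Math. 53, Amer. Math. Soc., 2002.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Ma} K. Matom\"aki, \emph{On the greatest prime factor of $ab+1$}, Acta Math. Hungar. 124 (2009), 115--123.

\bibitem{May} J. Maynard, \emph{Primes in arithmetic progressions to large moduli I: Fixed residue classes}, arXiv:2006.06572.

\bibitem{Me} J. Merikoski, \emph{On the largest prime factor of $n^2+1$}, J. Eur. Math. Soc. 25 (2023), 1253--1284.

\bibitem{Pa} A. Pascadi, \emph{On the exponents of distribution of primes and smooth numbers}, arXiv:2505.00653.

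\bibitem{SaSt} A. S\'ark\"ozy and C. L. Stewart, \emph{On prime factors of integers of the form $ab+1$}, Publ. Math. Debrecen 56 (2000), 559--573.

\bibitem{St} C. L. Stewart, \emph{On prime factors of integers which are sums or shifted products}, in: Anatomy of Integers, CRM Proc. Lecture Notes 46, Amer. Math. Soc., 2008, 275--287.

\bibitem{Te} G. Tenenbaum, \emph{Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., Grad. Stud. Math. 163, Amer. Math. Soc., 2015.

\bibitem{Zh} Y. Zhang, \emph{Bounded gaps between primes}, Ann. of Math. 179 (2014), 1121--1174.

\end{thebibliography}

\end{document}
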